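\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\osc}{\operatorname{osc}}

\title{Random planar maps with a prescribed profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The profile of a pointed planar map is the sequence of the sizes of the spheres around its distinguished vertex. We consider uniform quadrangulations whose whole profile is prescribed. When the rescaled profile converges to a function $a$, with bounded energy and a regular decay at the maximal height, we prove that the maps converge in law for the Gromov--Hausdorff--Prokhorov topology. The limit depends only on $a$, has profile $a$ and has Hausdorff dimension $4$. The same construction gives the conditional law of the Brownian sphere given its profile.
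\end{abstract}

\textit{Classification MSC:} 60D05; 05C80; 60F17

\section{Introduction}

A pointed measured metric space has \textit{profile} $a$ if its ball of radius $r$ has mass $\int_0^r a$ for every $r$. This work addresses an inverse question about profiles: what does a random surface look like when its profile is prescribed?

The direct question has received much attention. Haas \cite{H04} determined when a self-similar fragmentation tree has a profile. Ged \cite{G} did so for growth-fragmentations, including those obtained in \cite{BBCK} by slicing random maps at heights. The profile of the Brownian sphere is a translate of the density of the integrated super-Brownian excursion \cite{BJ}. It is continuously differentiable \cite{CM}, and Le Gall \cite{LG24} proved a Ray--Knight theorem for this density and its derivative.

For trees, the inverse question goes back to Aldous \cite{A98}, who constructed the Brownian tree conditioned on its profile; see \cite{BK,LWZ} for invariance principles. For the labelled trees that code maps, Bousquet-M\'elou and Chapuy \cite{BC} counted several families with a prescribed profile. To our knowledge no scaling limit was known for maps. The conditioning is singular, and it destroys the invariance under re-rooting on which the uniqueness proofs of Le Gall \cite{LG13} and Miermont \cite{M13} rely.

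We show that uniform quadrangulations with about $N^3a(j/N)$ vertices at distance $j$ from a point converge, with no extraction of a subsequence, to a random space $\mathcal S(a)$. For instance $a$ may be $\sin^3$, which is proportional to the profile of the round $4$-sphere. We obtain in this way an infinite-dimensional family of scaling limits of planar maps, and a disintegration of the Brownian sphere. We do not prove that $\mathcal S(a)$ is homeomorphic to the $2$-sphere for every $a$.

The proof runs as follows. Given its profile, the labelled tree of the map is a mixture of weighted spanning trees. We grow it from coarse to fine scales by sampling vertices. The branches of scale $s$ then appear at the same rates as in an unconditioned tree, up to a relative error $(s/N)^c$. Hence an unconditioned tree can be turned into the conditioned one by removing and inserting subtrees which are sparse at every small scale. We show that such surgeries hardly change distances.

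The paper is organized as follows. Section \ref{S2} recalls the coding of maps and describes the conditioned tree. Section \ref{S3} contains the main result, a toolbox, the study of the growing tree, and the proof. Section \ref{S4} deals with the Hausdorff dimension and Section \ref{S5} with the Brownian sphere. Three technical lemmas are proved in the Appendix.

\section{Preliminaries}\label{S2}

\paragraph{Labelled trees and quadrangulations.}
A labelled tree $t$ is a plane tree whose vertices carry integer \textit{levels} $\ell(x)$, which differ by at most $1$ along edges. It has $|t|$ edges and $2|t|$ corners, cyclically ordered along the contour. We write $\osc$ for the difference between the largest and smallest levels of a set.

Add a vertex $\partial_j$ of level $j$ for each $j<\min\ell$, and join $\partial_j$ to $\partial_{j-1}$. Join each corner of level $j$ to its \textit{successor}, which is the next corner of level $j-1$, or $\partial_{j-1}$ if there is none. Call this graph $Q(t)$ and its distance $d_t$. If only $\rho=\partial_{\min\ell-1}$ is kept, this is the Cori--Vauquelin--Schaeffer bijection with quadrangulations pointed at $\rho$, and levels are distances to $\rho$ up to a shift \cite{CS}. Following successors shows that
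\begin{equation}\label{contour}
\text{a contour interval with $\osc\le\sigma$ has $d_t$-diameter at most $2\sigma+2$.}
\end{equation}
We let $V_r(t)$ be the largest number of vertices of $t$ in a ball of radius $r$ of $Q(t)$.

We use the theorem of Le Gall and Miermont \cite{LG13,M13} in the following form. For a uniform rooted labelled tree with $n$ edges, the rescaled contour function, level function and distance between contour times converge jointly in law, for the uniform topology. The limiting distance is a measurable function of the first two limits, and it defines the Brownian sphere.

\paragraph{Bushes and the free growth.}
For $u>0$ put
\[
g=\frac{e^{-u}}{12},\qquad \mu=\sqrt{1-e^{-u}},\qquad \varrho=\frac{1-\mu}{1+\mu},\qquad s=\max(u^{-1/4},1),
\]
so that $\mu\asymp1-\varrho\asymp s^{-2}$. A \textit{bush} is a rooted labelled tree, up to a shift of levels, which may be grafted in a corner of another tree. The law $\pi_u(\beta)=g^{|\beta|}/(1+\varrho)$ is that of a geometric Galton--Watson tree with uniform level increments. For $x\ge1$,
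\begin{equation}\label{bush}
\begin{gathered}
\pi_u(\text{height}\ge xs^2\text{ or }\osc\ge xs)\le Cs^{-2}e^{-cx},\qquad
\pi_u\big(e^{|\beta|/(2s^4)}\big)\le1+Cs^{-2},\\
\pi_u(|\beta|\ge s^4)\ge cs^{-2}\quad\text{if }u\le1 .
\end{gathered}
\end{equation}
The bounds on height and size are classical. The bound on $\osc$ follows from \cite{BDG}: levels started from $0$ stay above $-j$ with probability $\frac{(1-z^j)(1-z^{j+3})}{(1-z^{j+1})(1-z^{j+2})}$, where $z\in(0,1)$ and $z+1+z^{-1}=3/\varrho$.

A \textit{branch} of length $l\ge1$ is a sequence of levels $b=(j_0,\dots,j_l)$ with steps in $\{-1,0,1\}$. Give independent rate $1$ clocks to the non-root vertices of a bush of law $\pi_{u_0}$, starting at time $u_0$. The following facts are read off the weights $g^{|\beta|}$. Given that no clock has rung by time $u$, the bush has law $\pi_u$. A first ring at a vertex with ancestral line $b$ occurs at rate
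\[
q^0_u(b)=\big(g(1+\varrho)^2\big)^l=(\varrho/3)^l .
\]
Given this ring, the $2l+1$ bushes in the corners around $b$ are independent with law $\pi_u$. We call this mechanism the \textit{free growth}. It is a discrete form of the growth of the Brownian forest in \cite{PW}.

\paragraph{The conditioned tree as a spanning tree.}
Fix positive integers $n_1,\dots,n_H$, and put $n_j=0$ for other $j$. Let $V$ be a set with $n_j$ elements of level $j$, and $T$ a uniform labelled tree with vertex set $V$. As an abstract tree, $T$ has weight $\prod_x(\deg x-1)!$. Given $T$, let $w_x$ be independent Gamma variables with parameters $\deg x$. The joint density is proportional to $\prod_xw_x^{\deg x-1}e^{-w_x}$. Put
\[
W_j=\sum_{\ell(x)=j}w_x,\qquad S_j=W_{j-1}+W_j+W_{j+1},\qquad p(i,j)=\frac{W_j}{S_i}\mathbf 1_{\{|i-j|\le1\}}.
\]
Given $w$, the tree $T$ is a weighted spanning tree with uniform cyclic orders. It can be generated by Wilson's algorithm \cite{W}, using the walk whose level follows the chain $p$ and which picks a vertex in each level proportionally to $w$.

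Let $U\subset V$ have $v_j\ge1$ vertices of total weight $X_j$ at each level $j$. Since the walk factors through levels, the matrix-tree theorem gives
\begin{equation}\label{FU}
F_U:=\sum_{\text{trees on }U}\ \prod_{x\in U}w_x^{\deg x-1}
=\prod_{1<j<H}X_j\ \prod_{j=1}^H(X_{j-1}+X_j+X_{j+1})^{v_j-1}.
\end{equation}
In particular, given $W$, the weights of the different levels are independent and uniform on simplices.

For a subtree $t$ with at least one edge, let $v_j$ be its number of vertices of level $j$, let $d_j$ be the sum of $\deg_tx-1$ over these vertices, and put
\[
\theta_j=\frac{v_j+d_j}{n_j+d_j},\qquad D(\theta)=\det\big(\delta_{ij}-p(i,j)(1-\theta_j)\big).
\]
We have $D(0)=0$, and $D_0=\partial_jD(0)/(W_jS_j)$ does not depend on $j$. Kill the chain $p$ with probability $\theta_i$ at each arrival at $i$. Then $\partial_j\log D(\theta)$ is the mean number $G_\theta(j)$ of arrivals at $j$ of this chain started from $j$. So, for $\theta'\ge\theta$,
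\begin{equation}\label{det}
1\le D(\theta')/D(\theta)\le\exp\sum_j(\theta'_j-\theta_j)G_\theta(j).
\end{equation}

\begin{lem}\label{formula}
For a labelled plane tree $t$ with vertices in $V$,
\[
\P(t\subset T\mid W)=\frac{D(\theta)}{D_0}\prod_j\frac{(n_j-1)!}{(n_j+d_j-1)!}\,\frac{W_j^{d_j}}{S_j^{v_j}}.
\]
\end{lem}

\begin{proof}
Condition first on $w$. A vertex of degree $d$ in $t$ contributes $w_x^{d-1}/(d-1)!$. By the matrix-tree theorem, the completions of $t$ have total weight $D(\theta^w)\prod_{x\notin t}S_{\ell(x)}$, where $\theta_j^w$ is the fraction of $W_j$ carried by $t$. The normalization is $F_V=D_0\prod_xS_{\ell(x)}$. Now integrate over the simplices. Under the resulting Dirichlet laws the $\theta^w_j$ are independent with means $\theta_j$, and $D$ is affine in each variable.
\end{proof}

The next identity is a variant of Joyal's correspondence between trees and mappings, which was adapted to profiles in \cite{BC}. Fix vertices $z_1,z_H$ of levels $1,H$. Given $w$, choose $z_j$ at each other level proportionally to $w$. For every remaining vertex $x$, let $f(x)$ be an independent step of the walk from $x$. For $A\subset V$, let $U(A)$ consist of the $z_j$, the cycles of $f$ and the orbits of $A$. Let $T^+(A)$ be the subtree of $T$ spanned by $A\cup\{z_1,z_H\}$.

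\begin{lem}\label{joyal}
Given $w$, the vertex set of $T^+(A)$ with the numbers $\deg x-1$ has the same law as $U(A)$ with the numbers $|f^{-1}(x)\cap U(A)|+\mathbf 1_{\{x\in\{z_2,\dots,z_{H-1}\}\}}$.
\end{lem}

\begin{proof}
Fix a set $U$ and numbers $(e_x)_{x\in U}$. In both models the constraint is that $e_x\ge1$ outside $A\cup\{z_1,z_H\}$. In both, the probability is the term $\prod w_x^{e_x}$ of $F_U$, with its coefficient, times the weight of the forests rooted on $U$, divided by $F_V$. One uses the two sides of \eqref{FU} for the two models.
\end{proof}

\section{Existence of the scaling limit}\label{S3}

\subsection{Main result}

For each $N$ let a profile $(n_j)_{1\le j\le H}$ be given; we omit the dependence on $N$. Let $Q_N$ be uniform among the rooted quadrangulations pointed at a vertex $\rho$ which have exactly $n_j$ vertices at distance $j$ from $\rho$, for all $j\ge1$. As a pointed metric space it is distributed as the quadrangulation coded by $T$.

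An interval $I$ of levels is \textit{$K$-regular at scale $L$} if $|I|\le KL$ and, over the levels within distance $L/K$ of $I$,
\[
K^{-1}L^3\le n_j\le KL^3,\qquad \sum_j(n_{j+1}-n_j)^2\le KL^5 .
\]
Our assumptions are the following.
\begin{enumerate}[label=(H\arabic*)]
\item $H/N\to h\in(0,\infty)$, and $N^{-3}n_{\lfloor Nx\rfloor}\to a(x)$ uniformly, where $a>0$ on $(0,h)$.
\item $\sum_{j\in\mathbb Z}(n_{j+1}-n_j)^2=O(N^5)$.
\item There is $K$ such that, for every small $\delta$, the interval $[H-9\delta N,H-2\delta N]$ is $K$-regular at scale $\delta N$ when $N$ is large.
\end{enumerate}
They hold for example when $n_j=\lceil N^3\sin^3(j/N)\rceil$ for $1\le j<\pi N$.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}. Divide the distances of $Q_N$ by $N$ and give mass $N^{-4}$ to each vertex. Then $(Q_N,\rho)$ converges in law, for the pointed Gromov--Hausdorff--Prokhorov topology, to a compact geodesic space $\mathcal S(a)$ with profile $a$. The law of $\mathcal S(a)$ depends only on $a$.
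\end{thm}

The limit is constructed from loop-erased diffusions in Lemma \ref{initial} and \eqref{limit}. Let $M_N(\delta)$ be the number of upcrossings of $[H-6\delta N,H-5\delta N]$ by the levels along the contour of $T$. Assumption (H3) serves only to show that
\begin{equation}\label{top}
\delta M_N(\delta)\to0\ \text{ in probability, as $N\to\infty$ and then $\delta=2^{-i}\to0$.}
\end{equation}

\subsection{Toolbox}

We start with the effect of grafting on distances. Part (i) reflects the fact that erasing a leaf collapses a face, see \cite{Ca}.

\begin{lem}\label{surgery}
Let $t$ be a subtree of $t'$.
\begin{enumerate}[label=\rm(\roman*)]
\item There is a $1$-Lipschitz map $Q(t')\to Q(t)$ fixing $t$. In particular $d_t\le d_{t'}$ on $t$, and $V_r(t')\le\sum_iV_r(t_i)$ whenever the subtrees $t_i$ cover $t'$.
\item If $t'$ is obtained by grafting one bush in a corner of $t$, then $V_r(t)\le3V_r(t')$.
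\item Suppose that $t'$ is obtained by grafting bushes with $\osc\le\sigma$, where $\sigma\ge1$, in a set $\mathcal C$ of corners. If an edge of $Q(t)$ is not an edge of $Q(t')$, then its ends are within $d_{t'}$-distance $C\sigma$ of one same corner of $\mathcal C$.
\end{enumerate}
\end{lem}

In (iii), a passage through $\rho$ is counted as a single edge.

\begin{proof}
For (i) and (ii), graft a bush $\beta$ in a corner of level $j$. Let $z_j,z_{j-1},\dots$ be the chain of successors of this corner in $Q(t)$. Send $x\in\beta$ to $z_{m(x)}$, where $m(x)$ is the minimal level on the ancestral line of $x$ in $\beta$. Levels do not drop between a corner and its successor. So $m$ changes by at most $1$ along an edge spanning a contour interval of $\beta$, and $m(x)=\ell(x)$ at the ends in $\beta$ of any other edge. This proves (i), by induction on the number of bushes.

Let $\Gamma$ be the set of the $z_i$ with $\min_\beta\ell\le i\le j$. In $Q(t')$ it splits into the chains $(z_i^-)$ and $(z_i^+)$, starting just before and just after $\beta$. Edges avoiding $\Gamma$ are unchanged, and an edge at $z_i$ becomes an edge at $z_i^-$ or $z_i^+$. Given $x$, let $i_0$ be the index of $\Gamma$ closest to $\ell(x)$. Then $|i-i_0|\le d_t(x,z_i)$ for all $z_i\in\Gamma$. By considering the last visit of a geodesic to $\Gamma$, we see that the ball of radius $r$ around $x$ in $Q(t)$ is covered by the balls of radius $r$ around $x,z_{i_0}^-,z_{i_0}^+$ in $Q(t')$.

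In (iii), the corner $x$ where the edge starts has a new successor in a bush grafted between $x$ and its old successor. The root of this bush has level at most $\ell(x)+\sigma$. All levels of $t'$ between $x$ and the old successor are at least $\ell(x)-\sigma-1$. The chains of successors of the three corners therefore merge within $C\sigma$ steps.
\end{proof}

The next two lemmas are proved in the Appendix.

\begin{lem}\label{volume}
For all integers $r\ge1$, $m\ge2$, and all $x\geq1$, $u>0$,
\[
\sum_\beta|\beta|\,g^{|\beta|}\mathbf 1_{\{V_r(\beta)\ge xr^4\}}\le C_m\,s^{12}r^{-10}x^{-m}.
\]
\end{lem}

Until Lemma \ref{toplem}, $I$ is any $K$-regular interval at scale $L$, and constants do not depend on the profile except through $K$.

\begin{lem}\label{weights}
The sum of $L^{-5}(W_j-2n_j)^2$ over the levels within distance $L/(2K)$ of $I$ is tight as $L\to\infty$.
\end{lem}

From now on we condition on $W$, on an event of probability close to $1$ where this sum is bounded. Near $I$ the chain $p$ then has comparable conductances $W_jW_{j+1}$, and $\sum_{|i-j|\le1}(3p(i,j)-1)^2\le C/L$.

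Run this chain, or the chain with uniform steps, until it moves by $r\le KL$ or leaves this neighbourhood of $I$. The number $N_j$ of visits to $j$ is dominated by a geometric variable with mean $Cr$. Let $\Lambda=\prod_i3p(j_{i-1},j_i)$ be the likelihood ratio of the two chains. The inequalities of Minkowski and Burkholder give, for both chains and every $m$,
\begin{equation}\label{walk}
\|N_j\|_m\le C_mr,\qquad \big\|\max|\log\Lambda|\big\|_m\le C_m(r/L)^{1/2}.
\end{equation}
Each chain is a martingale in its natural scale. So moving by $r$ takes a time of order $r^2$, and less than $r^2/x$ with probability at most $Ce^{-cx}$.

\begin{lem}\label{paths}
Let $j\in I$.
\begin{enumerate}[label=\rm(\roman*)]
\item Given $w$, the cycles of $f$ have on average at most $CL$ vertices of level $j$, and $T^+(A)$ has on average at most $C(1+|A|)L$.
\item Choose $z$ at level $j$ proportionally to $w$. The law of the path of $T$ from a given vertex $x$ to $z$ is within $C\varepsilon$, in total variation, of the law of the loop-erasure of the walk from $x$ stopped with probability $\varepsilon/L$ at each visit to level $j$.
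\end{enumerate}
\end{lem}

Starting Wilson's algorithm with a killed walk is a device of Peres and Revelle \cite{PR}.

\begin{proof}
(i) From a visit to $j$, run the walk until it moves by $cL$. It makes on average at most $CL$ visits to $j$. With probability bounded below it lasts $c'L^2$ steps, so that $\sum_iN_i^2\ge c''L^3$. By the birthday bound it then repeats a vertex with probability bounded below. Hence any orbit arrives at level $j$ on average at most $CL$ times, and a vertex $x$ of level $j$ is cyclic with probability at most $CLw_x/W_j$. We conclude with Lemma \ref{joyal}.

(ii) Let $\mathbf p$ and $\mathbf p'\le\mathbf p$ be the kernels of the walk and of the stopped walk, and put $\kappa=\varepsilon/L$. By \cite[Chapter 9]{LL}, a path $\gamma$ ending at $y$ has respective probabilities
\[
\mathbf p(\gamma)\frac{w_y}{W_j}\frac{\det(1-\mathbf p)_{V\setminus\gamma}}{\det(1-\mathbf p)_{V\setminus y}}
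\qquad\text{and}\qquad
\kappa\,\mathbf p'(\gamma)\frac{\det(1-\mathbf p')_{V\setminus\gamma}}{\det(1-\mathbf p')}.
\]
Since $\mathbf p-\mathbf p'$ has rank one, $\det(1-\mathbf p')=\kappa(W_j/w_y)\det(1-\mathbf p)_{V\setminus y}$. The second probability is thus at least $(1-\kappa)^{N_j(\gamma)}$ times the first, and (i) applies.
\end{proof}

\subsection{Growth of the skeleton}

Give independent rate $1$ clocks to the vertices with level in $I$. The \textit{skeleton} $T(u)$ is the subtree spanned by those which have rung by time $u$. Put
\[
\omega=L/s,\qquad u_0=\lambda_0L^{-4},\qquad u_*=c_*\log L,
\]
where $c_*\le1/100$ is a small absolute constant. ``With high probability'' (w.h.p.) means with probability tending to $1$ as $L\to\infty$ and then $\lambda_0\to\infty$. Let $I^-$ be the set of levels at distance at least $L/K$ from the complement of $I$.

We say that $T(u)$ is \textit{flat} if, for every interval $J$ of $\lceil s\rceil$ levels within distance $2s$ of $I^-$,
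\[
\sum_{j\in J}\Big(\Big|\frac{v_j}{n_j}-\mu\Big|+\Big|\frac{d_j}{n_j}-\mu\Big|\Big)\le\frac{\omega^{-1/20}}{s}.
\]
The next lemma is proved in the Appendix.

\begin{lem}\label{flat}
W.h.p., $T(u)$ is flat for all $u\in[u_0,u_*]$.
\end{lem}

Since $1-\varrho=2\mu/(1+\mu)$, flatness gives the same bound, up to a constant, for $\sum_J|\theta_j-(1-\varrho)|$. So $\theta_j\ge cs^{-2}$ for all but a small fraction of each $J$. The chain killed by $\theta$ therefore dies with probability at least $c$ before moving by $s$, and within $Cs^2$ steps. In particular $G_\theta(j)\le Cs$ on $I^-$.

\begin{lem}\label{confine}
Fix $\alpha>0$. W.h.p., no path of $T$ which is edge-disjoint from $T(u_0)$ crosses a subinterval of $I^-$ of length $\alpha L$.
\end{lem}

\begin{proof}
Consider the times $16^iu_0\le1$, followed by $\infty$. Given $T$, the weight of $T(u)$ at level $j$ dominates a sum of $v_j$ independent exponential variables, and $v_j\ge cL$ on most levels. So w.h.p., at all these times, the walk in $I^-$ hits the skeleton with probability at least $c$ before moving by $s$.

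Between one such time and the next, on average $O(\omega^4)$ clocks ring. By Wilson's algorithm, the line joining one of these vertices to the current skeleton is a loop-erased walk. It crosses some subinterval of $I^-$ of length $s\omega^{1/2}=L\omega^{-1/2}$ with probability at most $C\omega e^{-c\sqrt\omega}$. Hence w.h.p. no such crossing ever occurs. A path with levels in $I^-$ which is edge-disjoint from $T(u_0)$ consists of at most two portions of such lines for each $i$. The sum of the lengths $L\omega^{-1/2}$ is $O(L\lambda_0^{-1/8})$.
\end{proof}

\begin{lem}\label{toplem}
Assumption {\rm(H3)} implies \eqref{top}.
\end{lem}

\begin{proof}
Take $L=\delta N$ and the interval $I$ of (H3). By Lemma \ref{confine}, w.h.p. each upcrossing counted by $M_N(\delta)$ forces the contour of $T(u_0)$ to cross the middle third $J$ of $[H-6L,H-5L]$. This contour is a concatenation of a tight number of paths between sampled vertices. Apply Lemma \ref{paths}(ii) with $j$ the lower end of $J$. At each visit to $j$ the walk stops with probability $\varepsilon/L$, and it crosses $J$ before returning with probability $O(1/L)$. So the number of crossings by each path is tight. All bounds depend only on $K$. Thus $M_N(\delta)$ is tight as $N\to\infty$, uniformly in $\delta$.
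\end{proof}

From now on $\delta$ is fixed, $L=N$ and $I=[\delta N/2,H-\delta N/2]$. By (H1) and (H2) this interval is $K$-regular for some $K\ge4/\delta$. We call $[\delta N,H-\delta N]$ the \textit{bulk}.

Given $W$, the skeleton is a Markov process. Let $q_u(c,b)$ be the rate at which the branch $b$ appears in its corner $c$. We say that $b$ is \textit{regular} if it stays in $I^-$ and
\[
|q_u(c,b)/q^0_u(b)-1|\le\omega^{-1/50}.
\]

\begin{lem}\label{rates}
Let $\lambda_0$ be large, $u\in[u_0,u_*]$, and let $c$ be a corner in the bulk of a flat skeleton. The irregular branches have total $q^0_u$-rate at most $s^2\omega^{-10}$. Those staying in $I^-$ have total $q_u$-rate at most $s^2\omega^{-10}$.
\end{lem}

\begin{proof}
Let $b$ stay in $I^-$, and let $\theta'$ correspond to the enlarged tree. Take a ratio in Lemma \ref{formula} and sum over the choices of the new vertices. With $Y_j=W_jS_j/(n_j+d_j)$, this gives
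\begin{equation}\label{q}
q_u(c,b)=E\,\frac{D(\theta')}{D(\theta)}\,\frac{Y_{j_0}}{Y_{j_l}}\prod_{i=1}^lp(j_{i-1},j_i)(1-\theta_{j_i}).
\end{equation}
Here $E$ compares falling and rising factorials with powers, so that $0\le1-E\le Ce^uN^{-3}\sum_jN_j^2$. By \eqref{det}, the ratio of determinants lies between $1$ and $e^{Cls/N^3}$, and $s/N^3\ll s^{-2}$.

Put $x=\omega^{1/200}$. By the killing estimate, the branches with $l>xs^2$ have total rate at most $Cs^2e^{-cx}$. Fix $l\le xs^2$. By flatness, \eqref{walk} and Minkowski's inequality, the following holds under both chains outside an event of probability $O(\omega^{-20})$: the path moves by at most $xs$, and
\[
\sum_jN_j^2\le x^4s^3,\qquad |\log\Lambda|\le\omega^{-1/4},\qquad \sum_jN_j|\theta_j-(1-\varrho)|\le x^3\omega^{-1/20}.
\]
For such a path $Y_{j_0}/Y_{j_l}=1+O(\omega^{-1/20})$. Since $1/\varrho\le4e^u\le C\omega^{1/100}$, formula \eqref{q} gives $q_u/q_u^0=1+O(\omega^{-1/40})$. So the path is regular. We conclude by summing over $l$.
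\end{proof}

We turn to the coarse structure. Let $B_\lambda$ be the tree $T(\lambda N^{-4})$ with independent bushes of law $\pi_{\lambda N^{-4}}$ grafted in its corners. We mark it with a fixed number of the first sampled vertices. We disregard the event that too few clocks have rung, whose probability vanishes as $\lambda\to\infty$.

\begin{lem}\label{initial}
\begin{enumerate}[label=\rm(\roman*)]
\item As $N\to\infty$ and then $\lambda\to\infty$, $\P(|T(\lambda N^{-4})|\le\lambda^2N^2)\to1$.
\item Fix $\lambda$. Outside an event of arbitrarily small probability the following holds, for some $C$. The law of $T(\lambda N^{-4})$ is dominated by a measure of mass at most $C$ under which the level increments are independent and uniform. The tree $B_\lambda$, uniformly rooted, has size in $[N^4/C,CN^4]$ and equals any given bush $\beta$ with probability at most $CN^212^{-|\beta|}$.
\item As $N\to\infty$, the marked quadrangulation coded by $B_\lambda$, with distances divided by $N$, converges in law to a space $\mathcal S_{\delta,\lambda}(a)$ whose law depends only on $a,\delta,\lambda$.
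\end{enumerate}
\end{lem}

\begin{proof}
The skeleton is spanned by an asymptotically Poisson number of independent uniform vertices with level in $I$. Generate it by Wilson's algorithm, with the first path given by Lemma \ref{paths}(ii).

By Lemma \ref{weights}, the scale function and speed measure of the chain $p$ converge. Rescaled by $N$ in space and $N^2$ in time, the chain thus converges to the diffusion with generator
\[
\varphi\mapsto\tfrac13a^{-2}(a^2\varphi')'.
\]
By (H2), $a(x)^2\le C\min(x,h-x)$. So this diffusion never reaches $0$ or $h$, and it is positive recurrent. By \eqref{walk}, the chain is locally contiguous to the chain with uniform steps, so its occupation densities converge as well, to limits $\mathsf L^x_t$.

Two visits to level $j$ use the same vertex with probability $2/(n_j+1)$. By the Poisson limit in the birthday problem, the pairs of times at which the walks use the same vertex converge to a Poisson process with intensity $2\int\mathrm d\mathsf L^x_t\,\mathrm d\mathsf L^x_{t'}\,\mathrm dx/a(x)$. There are finitely many such pairs in bounded time, and their coordinates are distinct. Erasing loops and stopping at these collisions is therefore almost surely continuous. Letting $\varepsilon\to0$, we see that the labelled plane skeleton converges in law. Given the first path, each later diffusion has a bounded mean duration, by positive recurrence. This gives (i).

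For (ii), we may restrict to skeletons $t$ with a given number $m$ of sampled vertices, with $|t|\asymp N^2$, and with levels in a regular interval. Let $e_j$ be the basis vector at a level $j$ of $t$. Since $G_{e_j/N}\le CN$ on this interval, \eqref{det} gives
\[
D(\theta)\le D(\theta+e_j/N)\le CD(e_j/N)\le CN^5D_0.
\]
By Lemma \ref{formula}, the marked shape and levels of $t$ then have probability at most $CN^{5-4m}\prod_{\text{edges}}p$. This measure has bounded mass, as there are at most $2m-3$ lengths and one starting level to choose. By \eqref{walk} we may replace $\prod p$ by $C3^{-|t|}$, outside a set of small mass. Now add the bushes, use $\varrho^{-|t|}\le C$, and sum over the $O(N)$ shifts and $O(N^{4m})$ positions of the marks. A uniform root contributes a factor $O(N^{-4})$, and (ii) follows.

Finally, the coding functions of the forest of bushes converge \cite{Be}, the tilt $e^{-u|\beta|}$ having a continuous limit. Inserting this forest along the contour of the skeleton shows that the contour and level functions of $B_\lambda$ converge, together with the marks. By (ii) and the theorem of Le Gall and Miermont, the distances are tight. Moreover, in any joint limit they are given by the same measurable function of these two limits as for the Brownian sphere. This proves (iii).
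\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{The coupling}

We build a process of trees $B(u)$, made of a growing skeleton $\tau(u)$ and of a bush with clocks in each of its corners. It starts from $B(u_0)=B_{\lambda_0}$, with $\tau(u_0)=t_0:=T(u_0)$. A corner of $\tau(u)$ is \textit{true} if its level is in the bulk, and its vertex belongs to $t_0$ or to a branch grown in a true corner. The other corners follow the free growth, which does not change $B$. In a true corner $c$ we proceed as follows, for regular branches $b$.
\begin{itemize}
\item When a clock rings at a vertex with ancestral line $b$, we add $b$ to $\tau$ with probability $\min(1,q_u/q_u^0)$. Otherwise we \textit{remove} $b$ and $2l$ of its $2l+1$ bushes, keeping the first one.
\item At rate $(q_u-q_u^0)_+$ we \textit{insert} $b$ after the current bush, with $2l$ new independent bushes of law $\pi_u$, and we add $b$ to $\tau$.
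\end{itemize}
Removals and insertions are called \textit{jumps}. Each of them removes or grafts a single bush, and a given bush $\beta$ is inserted in $c$ at rate at most $|\beta|g^{|\beta|}$.

Regular branches appear in true corners at rates $q_u$. We use them as the growth of $T(u)$ in these corners, and let all the other growth of $T(u)$ occur at its own rates, independently of the bushes. The coupling \textit{fails} if flatness is lost, or if an irregular branch rings in a true corner, in $T$ or in $B$. After a failure $B$ follows the free growth. By the properties of the free growth, given the history of the skeletons, the bushes of $B(u)$ are independent with law $\pi_u$.

A flat skeleton has $O(N^4/s^2)$ corners in the bulk, and $\int_{u_0}^{u_*}N^4\omega^{-10}\,\mathrm du$ is small. By Lemmas \ref{flat}, \ref{confine} and \ref{rates}, w.h.p. there is no failure before $u_*$.

At time $u_*$ we replace the bushes in the true corners by those of $T$, and call the result $B(\infty)$. By flatness $1-v_j/n_j\le N^{-c}$ at that time. By Lemma \ref{formula}, as in \eqref{q}, any $i$ given true corners all receive non-trivial bushes with probability at most $(CN^{-c})^i$. For the same reason these bushes w.h.p. have bounded height.

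\subsubsection{Stability of distances}

Let $\kappa>0$ be a small absolute constant and $\eta=\kappa/10$. Put $\omega_0=\lambda_0^{1/4}$, $\omega_{k+1}=\omega_k^{1+\kappa}$, and, as long as $\omega_k\le N$,
\[
s_k=N/\omega_k,\qquad u_k=s_k^{-4},\qquad t_k=\tau(u_k),\qquad P_k=\omega_k^\eta,\qquad\sigma_k=P_k^3s_k .
\]
\textit{Stage} $k$ is the period $[u_k,u_{k+1}]$. The last stage runs until $u_*$ and includes the final replacement.

\begin{prop}\label{stable}
There is $k_2=k_2(\lambda_0)$ such that the following holds w.h.p. For every $k$ and every $u$ in stage $k$, the part of $B(u)$ growing in any corner of $t_k$ has $\osc\le\sigma_k$. If moreover $k\ge k_2$, then on $t_k\times t_k$,
\begin{equation}\label{distort}
d_{B(u)}\le(1+C/P_k)\,d_{B(u_k)}+C\sigma_k,\qquad d_{B(u_k)}\le(1+C/P_k)\,d_{B(u)}+C\sigma_k .
\end{equation}
\end{prop}

\begin{proof}
We drop the index $k$ from $\omega,s,P,\sigma$. Partition the contour of $t_k$ into \textit{blocks} of between $Ps^2$ and $3Ps^2$ consecutive corners. A jump of stage $k$ is located at the corner of $t_k$ in which it takes place.

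\medskip\noindent\textit{Step 1: estimates on trees.}
All growth rates are at most $2q_u^0$. The mean number of corners of $\tau(u)$ thus grows at relative rate at most $4\sum_ll\varrho^l=1/(e^u-1)$. Give weight $2^i$ to a corner whose ancestral line uses $i$ branches; the total weight grows at most twice as fast. By Lemma \ref{initial}(i) and Markov's inequality, w.h.p. the following holds at all stages.
\begin{enumerate}[label=(\alph*)]
\item The numbers of blocks, and of branches grown before the end of the stage, are at most $\omega^C$. Each ancestral line of $t_k$ uses at most $P$ branches.
\end{enumerate}
Union bounds based on \eqref{bush}, Gaussian bounds for the chain with uniform steps, and Lemma \ref{volume} then give the following.
\begin{enumerate}[label=(\alph*),resume]
\item Any portion of a branch of $t_k$ with at most $3Ps^2$ edges has $\osc\le Ps$.
\item At time $u_k$ the bushes of each block have total size at least $s^4$. These bushes taken together, and also each inserted bush, have size at most $P^2s^4$ and contain at most $P^3\omega^{4\kappa}$ clocks ringing during the stage. Each of the bushes has height at most $2Ps^2$ and $\osc\le3Ps$.
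\item Each inserted bush, and for $k=0$ each bush of $B(u_0)$, satisfies $V_r\le r^4(N/r)^\eta$ for $1\le r\le3P^4s$.
\end{enumerate}
For (d), the bound of Lemma \ref{volume} is summed over dyadic $r$ and over at most $\omega^Cs^2$ corners. It is integrated over a time at most $\omega^Cs^{-4}$ for insertions, and divided by $|\beta|\ge r^4$ for initial bushes. The total is at most $C_m\omega^C\sum_r(N/r)^{14-\eta m}$, with $m$ arbitrary.

\medskip\noindent\textit{Step 2: jumps are sparse.}
Choose at time $u_k$ a family of at most $P^{20}$ blocks. Until the $J_0$-th jump in this family, and as long as (c) holds, at most $\omega^{7\kappa}$ clocks ring in it and it carries at most $\omega^{8\kappa}s^2$ corners of $\tau$. Each ring causes a removal with probability at most $\omega^{-1/50}$. The integral of $\sum_bq^0_u(b)$ over the stage is $O(\omega^{2\kappa}s^{-2})$. So the integrated jump rate is at most $\omega^{11\kappa-1/50}$.

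We count the final replacement as one jump at each corner of $t_k$ which it is the first to modify. This requires either a clock present at time $u_k$ which has not rung by $u_*$, or a non-trivial bush of $T$. There are at most $\omega^{C\kappa}$ candidates, and any $i$ of them occur with probability at most $(CN^{-c})^i$.

For $\kappa$ small, the family therefore has $J_0$ jumps with probability $O(\omega^{-cJ_0})$. Choose the constant $J_0$ large. Then w.h.p., at every stage, there are fewer than $J_0$ jumps in each block, and in each of the $\omega^C$ families specified below. With (c) this proves the first assertion. Put $J=5J_0$.

\medskip\noindent\textit{Step 3: one stage.}
Cut $t_0$ into paths whose inner vertices have degree $2$. Assign each corner of $t_0$ to the path containing the next edge of the contour. A \textit{piece} is one of these paths together with everything growing in its corners, which form two contour intervals. Let $\Pi(u)$ be a piece of $B(u)$, or $B(u)$ itself. Assume that
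\begin{align}
&\text{paths of $t_0\cap\Pi$ with at most $3Ps^2$ edges have $\osc\le Ps$,}\label{h1}\\
&V_{3P^4s}(\Pi(u_k))\le P^{20}s^4.\label{h2}
\end{align}
We claim that \eqref{distort} holds for $\Pi$ and that, except at the last stage,
\begin{equation}\label{update}
V_r(\Pi(u_{k+1}))\le3^J\big(V_r(\Pi(u_k))+Jr^4(N/r)^\eta\big),\qquad 1\le r\le s.
\end{equation}

By (a)--(c), \eqref{h1} and \eqref{contour}, a block contained in $\Pi$ has, with its bushes, diameter at most $\sigma$ in $Q(\Pi(u_k))$. To each such block associate the family of blocks of $\Pi$ lying, with their bushes, within distance $3P^4s$ of its first vertex. By (c) and \eqref{h2} it has at most $P^{20}$ members. These are the families of Step 2; there are at most two for each block. At most four blocks are only partly in $\Pi$. Hence \textit{every ball of radius $P\sigma$ in $Q(\Pi(u_k))$ contains the locations of at most $J$ jumps}.

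Let $\Pi^\circ$ be $\Pi(u_k)$ with the bushes emptied at all locations of jumps, and write $d^\circ$ for its distance. It is a subtree of $\Pi(u)$ throughout the stage, so $d^\circ\le d_{\Pi(u)}$.

Take a path of $Q(\Pi^\circ)$ of length at most $P\sigma/2$, and follow it in $Q(\Pi(u_k))$. By Lemma \ref{surgery}(iii), each missing edge is associated with a location. On meeting such an edge, we go at cost $C\sigma$ to the end of the last edge associated with the same location. Each location is used once. If $J+1$ of them were used, they would all lie within distance $P\sigma/2+C(J+1)\sigma\le P\sigma$ of the starting point, which is impossible. Thus the length increases by at most $CJ\sigma$.

It follows that $d^\circ$-balls of radius $P\sigma/2$ contain at most $J$ jumps, and hence so do $d_{\Pi(u)}$-balls of that radius. The same argument then applies in $Q(\Pi(u))$ to paths of length at most $P\sigma/4$. Cutting geodesics into such paths gives
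\[
d^\circ\le d_{\Pi(u)}\le(1+C/P)\,d^\circ+C\sigma
\]
for all $u$ in the stage, whence \eqref{distort}.

Now take a ball of radius $r\le s$ in $Q(\Pi(u_{k+1}))$. It lies within $C\sigma$ of a vertex $x$ of $t_k$. Jumps at different locations commute. First undo those at $d^\circ$-distance more than $P\sigma/4$ from $x$. By Lemma \ref{surgery}(i) and (iii), this changes no edge near the ball. Then undo the remaining jumps, of which there are at most $J$. By Lemma \ref{surgery}, a removal multiplies $V_r$ by at most $3$, and inserting $\beta$ adds at most $V_r(\beta)$. With (d), this gives \eqref{update}.

\medskip\noindent\textit{Step 4: starting the induction.}
The constant in Lemma \ref{initial}(ii) depends on $\lambda_0$, so we cannot check \eqref{h2} for the whole tree at stage $0$. This is why we use pieces. Given $\lambda_0$, we make the following choices, each with an error probability at most $1/\lambda_0$.

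By Lemma \ref{initial}(ii), there is $k_1$ such that \eqref{h1} holds for the whole tree when $k\ge k_1$. By the same lemma and Lemma \ref{volume} with $u=N^{-4}$, there is $r_0>0$ such that $V_r(B(u_0))\le r^4(N/r)^\eta$ for $r\le r_0N$.

Next cut $t_0$ into a number of paths which is bounded independently of $N$. Take them so short that each has $\osc\le s_{k_1}$, and that all but $(r_0N)^4$ vertices of each piece lie in a single bush. This is possible because the rescaled sizes of the bushes converge to the jumps of a subordinator without drift. Then \eqref{h1} holds for every piece at all stages.

We show by induction that each piece satisfies
\[
V_r(\Pi(u_k))\le A_kr^4(N/r)^\eta\quad\text{for }1\le r\le3P_k^4s_k,
\]
where $A_0=9$ and $A_{k+1}=3^J(A_k+J)$. Let $k=0$. A piece is obtained from $B(u_0)$ by removing two bushes, so Lemma \ref{surgery}(ii) settles the case $r\le r_0N$. For larger $r$, apply (d) to the largest bush. If $\lambda_0$ is large, then $A_k\le P_k$ and $3P_{k+1}^4s_{k+1}\le s_k$ for all $k$. The bound at stage $k$ thus implies \eqref{h2}, and \eqref{update} gives the bound at stage $k+1$.

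Finally, take $k_2\ge k_1$ such that $P_{k_2}$ exceeds the number of pieces. For $k\ge k_2$, Lemma \ref{surgery}(i) gives $V_{3P^4s}(B(u_k))\le81P^{19}s^4$. So Step 3 applies to the whole tree.
\end{proof}

\subsubsection{Conclusion}

We first bound the effect of the extreme levels. Let $t\subset t'$, where $t'$ has levels in $[-\delta N,H+\delta N]$ and $t'\setminus t$ has no level in $(3\delta N,H-3\delta N)$. Suppose that the contour of $t'$ has at most $M$ excursions above $H-7\delta N$ which reach $H-4\delta N$.

Each of these excursions has $d_{t'}$-diameter $O(\delta N)$ by \eqref{contour}. So does the set of vertices of level at most $3\delta N+1$. Every edge of $Q(t)$ missing from $Q(t')$ has both ends in one of these $M+1$ sets, and every grafted bush lies in one of them. Using each set at most once along a geodesic, we get
\begin{equation}\label{ends}
d_t\le d_{t'}\le d_t+C\delta(M+1)N\ \text{ on }t,\qquad \max_{x\in t'}d_{t'}(x,t)\le C\delta N.
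\end{equation}

Fix $\lambda_0$ large, and then $u=\lambda N^{-4}$ in a stage $k\ge k_2$. Realize $B_\lambda$ by giving to the true corners of $T(u)$ the bushes of $B(u)$, and new bushes to its other corners. By \eqref{bush} and Lemma \ref{initial}(i), the latter w.h.p. have $\osc\le\delta N$. The sum $\sum_k\sigma_k/N$ is small. So by Proposition \ref{stable}, the trees hanging on $t_0$ in $B(\cdot)$ also have $\osc\le\delta N$. Consequently $T$, $B(\infty)$, $B(u)$ and $B_\lambda$ all have at most $M_N(\delta)$ excursions as above.

The trees $T$ and $B(\infty)$ differ only by bushes grafted on a common subtree at levels outside the bulk. The same is true of $B(u)$ and $B_\lambda$. By Lemma \ref{confine} and the preceding bounds, \eqref{ends} applies to each of the four trees. Finally, by Proposition \ref{stable}, the spaces coded by $B(u)$ and $B(\infty)$ are at Gromov--Hausdorff distance at most
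\[
C\sum_{i\ge k}(N/P_i+\sigma_i),
\]
since their diameters are $O(N)$. Divided by $N$, this tends to $0$ as $\lambda\to\infty$.

All these comparisons respect the marks, and move $\rho$ by $O(\delta N)$. The marks are uniform among the vertices with level in $I$, which carry almost all the mass when $\delta$ is small. Write $\operatorname{dist}$ for the Prokhorov distance between laws of marked compact spaces. By \eqref{top} and Lemma \ref{initial}(iii),
\[
\lim_{\delta=2^{-i}\to0}\ \limsup_{\lambda\to\infty}\ \limsup_{N\to\infty}\ \operatorname{dist}\big(Q_N/N,\ \mathcal S_{\delta,\lambda}(a)\big)=0.
\]
The laws of $Q_N/N$, with any given number of uniform marks, therefore form a Cauchy sequence. Their limit satisfies
\begin{equation}\label{limit}
\lim_{\delta=2^{-i}\to0}\ \limsup_{\lambda\to\infty}\ \operatorname{dist}\big(\mathcal S(a),\ \mathcal S_{\delta,\lambda}(a)\big)=0,
\end{equation}
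so it depends only on $a$.

The total masses converge, so the sequence is also tight for the Gromov--Hausdorff--Prokhorov topology. By the law of large numbers, a limit is determined by its marked versions. This proves the convergence. The limit is geodesic, as a limit of rescaled graphs, and it has profile $a$ by (H1). \qed

\section{Hausdorff dimension}\label{S4}

\begin{thm}
Under the assumptions of Theorem \ref{main}, $\dim_H\mathcal S(a)=4$ almost surely.
\end{thm}

\begin{proof}
We work on the event of Proposition \ref{stable}, with $k\ge k_2$ fixed as $N\to\infty$.

\textit{The upper bound.} The blocks meeting $[3\delta N,H-3\delta N]$ consist of true corners. By flatness there are $O(\omega_k^4)$ of them. Each one, with what grows in it, is a contour interval of $T$ with $\osc=O(\sigma_k)$. So the corresponding part of $\mathcal S(a)$ is covered by $O(\omega_k^4)$ sets of diameter $O(\omega_k^{3\eta-1})$, and has dimension at most $4/(1-3\eta)$. The highest vertices of $Q_N$ are covered by $M_N(\delta)$ sets of diameter $O(\delta N)$. By \eqref{top}, the points at height $h$ form a set of dimension at most $1$.

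\textit{The lower bound.} Suppose that the first mark $x$ has level in $[4\delta N,H-4\delta N]$. The ball of radius $s_k$ around $x$ is the same in $Q(T)$ and $Q(B(\infty))$. By \eqref{distort}, applied to all stages from $k$ on, it grows from corners of $t_k$ within $d_{B(u_k)}$-distance $C\sigma_k$ of $x$. These belong to at most $P_k^{20}$ blocks. By Step 2, the ball contains at most $2\omega_k^{7\kappa}$ vertices sampled during $[u_k,2u_k]$.

The clocks are independent of $T$. Hence, up to a probability which is summable in $k$, the ball has at most $\omega_k^{8\kappa}s_k^4$ vertices. In the limit, the mass measure thus has lower local dimension at least $(4-8\kappa)/(1+\kappa)$ at the marked point, with probability arbitrarily close to $1$. The mass distribution principle gives the same bound for the dimension.

We conclude by letting $\lambda_0\to\infty$, $\delta\to0$ and $\kappa\to0$.
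\end{proof}

\section{Application to the Brownian sphere}\label{S5}

Let $\mathbf S$ be the pointed Brownian sphere, normalized as the limit of uniform quadrangulations with $N^4$ faces and distances divided by $N$. Let $\mathbf a$ be its profile.

\begin{thm}
Almost surely, \eqref{limit} defines a law $\mathcal S(\mathbf a)$, and this is the conditional law of $\mathbf S$ given $\mathbf a$.
\end{thm}

\begin{proof}
Given its profile, a uniform pointed quadrangulation is distributed as $Q_N$. We check (H1), (H2) and \eqref{top} for this random profile.

Bousquet-M\'elou and Janson \cite{BJ} prove that the rescaled profile converges in law for the uniform norm. The convergence is joint with that of the maps, since the limit is the density of the limiting height measure. Their proof rests on the bound
\[
\E\Big|\sum_jn_je^{ij\vartheta}\Big|^2\le\frac{CN^8}{1+N^4\vartheta^4},\qquad|\vartheta|\le\pi.
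\]
By Parseval's identity this gives $\E\sum_j(n_{j+1}-n_j)^2=O(N^5)$. The set $\{\mathbf a>0\}$ is an interval, by the corresponding property of one-dimensional super-Brownian local time \cite{MP,Ho} and scaling.

The limiting level function is H\"older of every order less than $1/4$, with a constant having all moments. The time it spends within $6\delta$ of its maximum has mean $O(\delta^{4-\varepsilon})$ for every $\varepsilon>0$, by symmetry and the volume estimates of \cite[Section 6]{LG10}. Each upcrossing counted by $M_N(\delta)$ uses part of this time, and its duration is bounded below by the H\"older estimate. Hence $\limsup_N\P(M_N(\delta)>\delta^{-1/2})\le C\delta^c$, which is summable over dyadic $\delta$.

By Skorokhod's representation we may assume, along a subsequence, that the rescaled profiles, heights and energies converge almost surely, as do the conditional probabilities of these events given the profile. Then (H1), (H2) and \eqref{top} hold almost surely. By the proof of Theorem \ref{main}, the conditional laws of the maps converge to $\mathcal S(\mathbf a)$. It remains to integrate against bounded continuous functions of the profile and of the space.
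\end{proof}

Slicing the Brownian sphere at heights produces the tree associated with the parameter $\theta=3/2$ in \cite{BBCK,G}; see also \cite{LR}. This tree is a function of the pointed space, so the theorem also gives its law conditionally on its profile.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{volume}]
Rooted quadrangulations with weights $12^{-n}$ are coded by Galton--Watson trees with positive levels, rooted at level $1$ \cite{CD}. The offspring laws are geometric. The mean matrix is $R_iR_j/12$ for $|i-j|\le1$, where $R_i=\frac{2i(i+3)}{(i+1)(i+2)}$. After conjugation by $R$, its Green function is a multiple of that of $-\Delta+12R_i^{-2}-3$ on the positive integers. The potential is positive and equals $12i^{-2}+O(i^{-3})$, so the two basic solutions have orders $i^4$ and $i^{-3}$. Therefore $G(i,j)\le C(i\wedge j)^4(i\vee j)^{-3}$.

Let $f_m(i)$ be the $m$-th moment of the number of vertices of level at most $r$, when the root has level $i$. Summing $G$ gives $f_1(i)\le Cr^2\min((i/r)^2,(r/i)^3)$. For $m\ge2$, $f_m$ is obtained by applying $G$ to a sum of products of at least two lower moments at neighbouring levels. By induction this sum is at most $C_mr^{4m-4}\min((i/r)^4,(r/i)^6)$, and so
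\[
f_m(i)\le C_mr^{4m-2}\min((i/r)^4,(r/i)^3).
\]
In particular $f_m(1)\le C_mr^{4m-6}$.

Suppose that a quadrangulation with $n$ faces has a ball of radius $r$ with at least $v=xr^4$ vertices. Then for at least $v$ of its $4n$ rootings, the ball of radius $2r$ around the root has at least $v$ vertices. There are $n+2$ ways to point it, and $n^3e^{-un}\le Cs^{12}$. By Markov's inequality the sum in the lemma is at most $C_ms^{12}v^{-m-1}r^{4m-6}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weights}]
Given $T$, the variable $W_j$ is Gamma with a parameter between $n_j$ and $2(n_{j-1}+n_j+n_{j+1})$. So $W_j\asymp L^3$ near $I$, with probability tending to $1$. By \eqref{FU}, $W$ has density $e^{-\Phi}$, where $\Phi$ is convex and
\[
\partial_j\Phi=1-\frac{n_j}{W_j}-\sum_{|i-j|\le1}\frac{n_i-1}{S_i}.
\]
Integration by parts gives $\E(\partial_j\Phi)^2=\E\,\partial_j^2\Phi=O(L^{-3})$. Moreover $\partial_j\Phi(2n)=O(L^{-3})\big(1+\sum_{|i-j|\le2}|n_{i+1}-n_i|\big)$.

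Put $x=(W-2n)/L^3$ and write $\nabla\Phi(W)-\nabla\Phi(2n)=Ax$, where $A$ is $L^3$ times an averaged Hessian. Near $I$, the vector $x$ is bounded and $L\|Ax\|^2$ is tight. There the matrix $A$ is symmetric, five-diagonal, bounded and uniformly positive definite. Let $\chi$ be a cutoff with increments $O(1/L)$. Then
\[
c\|\chi x\|^2\le\langle\chi x,A\chi x\rangle
=\langle\chi x,\chi Ax\rangle-\tfrac12\sum_{i,j}A_{ij}(\chi_i-\chi_j)^2x_ix_j
\le\|\chi x\|\,\|\chi Ax\|+\frac CL .
\]
So $L\|\chi x\|^2$ is tight.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
Fix $u\in[u_0,u_*]$. In this proof constants may contain a factor $e^{\pm Cu}$, with $C$ absolute. We choose $c_*$ so that these factors never exceed $C\omega^{1/100}$.

\medskip\noindent\textit{An equation for the skeleton.}
We use Lemma \ref{joyal}, and reveal the orbits of the sampled vertices as their clocks ring. Let $o_j$ and $\iota_j$ be the numbers of steps leaving and reaching level $j$. By Lemma \ref{paths}(i), we may replace $(v_j,d_j)$ by $(o_j,\iota_j)$, with errors whose sum over $I$ has mean $O(L^2)$. Put $x_j=o_j/(n_j-1)$ and $y_j=\iota_j/n_j$. Both are bounded.

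The weights are uniform on simplices, so the arrivals at level $j$ form a P\'olya urn. The next one finds a new vertex with probability $(n_j-1-o_j)/(n_j+1+\iota_j)$. New vertices are also sampled at rate $1$. It follows that $e^u(n_j-1-o_j)(n_j+\iota_j)$ is a martingale. Summing its conditional variances gives
\[
(1-x_j)(1+y_j)=e^{-u}+\xi_j,\qquad \E\xi_j^2\le CL^{-3}\Big(\mu^2+\sum_{|i-j|\le1}\E x_i^2\Big),
\]
where the $\xi_j$ are centred and orthogonal.

With $F=xy-\mu^2$, this identity yields $y-x=F+\xi$ and $(1-x)F=x^2-\mu^2+x\xi$. Hence
\begin{equation}\label{yx}
y_j-x_j=A_j(x_j^2-\mu^2)+\xi_j+O(x_j|\xi_j|),\qquad c\le A_j\le C.
\end{equation}
Indeed, if $x\le(1+\mu)/2$, divide by $1-x$. Otherwise either $|\xi|\ge c$, or $c\le F\le C$.

The net number of steps from level $j$ to level $j+1$ is $o_jp(j,j+1)-o_{j+1}p(j+1,j)+\zeta_j$. The $\zeta_j$ are centred, orthogonal at distance at least $2$, and $\E\zeta_j^2\le\E(o_j+o_{j+1})$. Put
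\[
\mathcal L\varphi_j=\sum_{i=j\pm1}L^{-6}W_iW_j(\varphi_i-\varphi_j),\qquad\gamma_j=\frac{L^3(n_j-1)}{W_jS_j}\asymp1 .
\]
Note that $\sum_j(\gamma_{j+1}-\gamma_j)^2\le C/L$. Computing $\iota_j-o_j$ in two ways gives
\begin{equation}\label{pde}
\mathcal L(\gamma x)_j=A'_j(x_j^2-\mu^2)+r_j+Z_j,
\end{equation}
where $c\le A_j'\le C$, $|r_j|\le Cx_j(|\xi_j|+L^{-3})$ and $Z_j=L^{-3}(n_j\xi_j+\zeta_j-\zeta_{j-1})$.

\medskip\noindent\textit{An a priori bound.}
Let $\chi=\chi_0^4$, where $\chi_0$ is a smooth cutoff of width of order $L$ in the natural scale of $\mathcal L$, supported in $I$. Then $|\mathcal L\chi|\le C(L^{-2}\chi_0^2+L^{-4})$. Multiply \eqref{pde} by $\chi$, sum, and take expectations. The term $Z$ vanishes. Young's inequality absorbs the terms in $x\mathcal L\chi$ and $r$, and gives
\[
\sum_j\chi_j\E x_j^2\le C(L\mu^2+L^{-3})\le CL\mu^2.
\]
All sums below are over an interval on which $\chi=1$, and which contains $I^-$ with a margin of order $L$. There we get
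\[
\sum\E\xi_j^2\le C\mu^2L^{-2},\qquad\sum\E\zeta_j^2\le C\mu L^4,\qquad\sum\E|r_j|\le C\mu^2L^{-1/2}.
\]

\medskip\noindent\textit{Removing the noise.}
Extend $\mathcal L$ to $\mathbb Z$ with constant conductances outside this interval, and extend $\xi$, $\zeta$ and the increments of $\gamma$ by zero. Let $\psi\in\ell^2$ solve $(\mathcal L-\mu)\psi=Z-\mu\mathcal L\gamma$. The Green function of $\mu-\mathcal L$ is at most $Cse^{-c|i-j|/s}$, and its increments are at most $Ce^{-c|i-j|/s}$. By orthogonality,
\[
\E\|\psi\|^2\le C\big(s^3\mu^2L^{-2}+s\mu L^{-2}+s^2\mu^2L^{-1}\big)\le C\mu^2s/\omega .
\]

Put $e=x-\mu$ and $\varphi=\gamma e-\psi$, so that $\mathcal L\varphi=A'e(x+\mu)+r-\mu\psi$. Let $\Theta$ be the convex function with $\Theta(0)=0$ whose derivative is the identity truncated to $[-\mu,\mu]$. By convexity, $\Theta'(\varphi)\mathcal L\varphi\le\mathcal L\Theta(\varphi)$. We have $x+\mu\asymp\mu+|e|$. Distinguishing whether or not $|\psi|\le c|e|$, we find
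\[
\Theta'(\varphi)\big(A'e(x+\mu)-\mu\psi\big)\ge c\mu e^2-C\mu\psi^2 .
\]
Sum against a smaller cutoff $\chi'$, equal to $1$ on a neighbourhood of $I^-$. Using $\Theta(\varphi)\le\mu|\varphi|$ and $\sum\E|\varphi_j|\le CL\mu$, we obtain
\[
\sum_j\chi'_j\E e_j^2\le C\Big(\E\|\psi\|^2+\sum\E|r_j|+\mu/L\Big)\le C\mu^2s\,\omega^{-1/2}.
\]
By \eqref{yx}, the same bound holds for $y-\mu$.

\medskip\noindent\textit{Conclusion.}
By the inequalities of Markov and Cauchy--Schwarz, all the sums in the definition of flatness are $O(\omega^{-1/16}/s)$, outside an event of probability $O(\omega^{-1/3})$. This includes the errors of mean $O(L^2)$ from the first step. Apply this on a grid of times with consecutive ratios $1+\omega^{-1/16}$. The probabilities sum to a quantity which vanishes as $L\to\infty$ and then $\lambda_0\to\infty$. Since $v_j$ and $d_j$ are non-decreasing in $u$, flatness follows at all times.
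\end{proof}

\end{document}
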